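\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Or}{{\rm O}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Irr}{{\rm Irr}}
\newcommand{\Wh}{{\rm Wh}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\wt}[1]{\overline{#1}}
\newcommand{\mfr}[1]{\mathfrak{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NW}{\mathcal{N}_{\rm Wh}}
\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\into}{\hookrightarrow}

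\begin{document}

\title[Howe duality for higher metaplectic covers]{Raisable nilpotent orbits and Howe duality for higher metaplectic covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Friedberg and Ginzburg extended the theta correspondence to covers of odd degree $n$ of orthogonal and symplectic groups, and conjectured that their local construction is a correspondence. We prove the Howe duality conjecture in this setting, for all orthogonal-symplectic pairs and over every $p$-adic field containing the $n$-th roots of unity. The proof rests on the raising of nilpotent orbits. We also show that big theta lifts have finite length.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb{Q}_p$. Let $V$ be a quadratic space of dimension $k$ and $W$ a symplectic space of dimension $2l$ over $F$. The Howe duality conjecture asserts that the irreducible quotients of the Weil representation of $\Or(V)\times {\rm Mp}(W)$ occur with multiplicity one and form the graph of a bijection. After the work of Howe and Kudla \cite{Kud86}, it was proved by Waldspurger \cite{Wal90} for $p\ne 2$ and by Gan--Takeda \cite{GT16} for all $p$. Pairs of general linear groups were treated by M\'inguez \cite{Min08}.

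Now let $n=2b+1\geq 3$, and assume that $F$ contains the group $\mu_n$ of all $n$-th roots of unity. There is no Weil representation on an $n$-fold cover, but Friedberg and Ginzburg \cite{FG20} found a substitute. Let $J_m$ be the irreducible $\mfr{sl}_2$-module of dimension $m$ with its invariant form, and set
$$\WW=(V\otimes J_{n-1})\oplus W.$$
This symplectic space carries a nilpotent endomorphism $f$ of type $((n-1)^k,1^{2l})$, whose reductive centralizer is $\Or(V)\times\Sp(W)$. Let $\Theta(\WW)$ be the theta representation of the $n$-fold cover of $\Sp(\WW)$. The substitute is its generalized Whittaker module
$$\Omega_{V,W}:=\Wh_f(\Theta(\WW)).$$
It is a genuine representation of $\wt{\Or}(V)\times\wt{\Sp}(W)$. The first cover has degree $n$, and the second has degree $n$ or $2n$ according as $k$ is even or odd. For $n=1$ the same recipe gives the Weil representation.

In \cite[\S 1]{FG20} the resulting local map is described as conjecturally a correspondence, and the analogue of the Howe conjecture is left open. That paper treats split special orthogonal groups. Locally, it shows that the lift is functorial for unramified principal series in general position in the equal rank case. The global lift is studied further in \cite{FG21}, and liftings with other kernels appear in \cite{BFG06, Les19}. The orbits attached to $\Theta(\WW)$ in the tame case are studied in \cite{FG20, GLT25, KOW}. We know of no earlier proof of Howe duality for $\Omega_{V,W}$.

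The argument of \cite{GT16} uses the M{\oe}glin--Vign\'eras--Waldspurger involution and the fact that the Weil representation of an orthogonal sum is a tensor product. Neither is available here. In particular, passing to the contragredient inverts the character of $\mu_n$.

\subsection{Main results}
Write $\Irr$ for the set of irreducible genuine representations. For $\sigma\in\Irr(\wt{\Or}(V))$, the maximal $\sigma$-isotypic quotient of $\Omega_{V,W}$ has the form $\sigma\otimes\Theta(\sigma)$. We define $\Theta(\pi)$ for $\pi\in\Irr(\wt{\Sp}(W))$ in the same way.

\begin{thm}\label{T:main}
Let $n\geq 3$ be odd, and let $F$ be any $p$-adic field containing $\mu_n$. Let $V$ and $W$ be arbitrary.
\begin{enumerate}
\item[(i)] The representations $\Theta(\sigma)$ and $\Theta(\pi)$ have finite length.
\item[(ii)] For every $\sigma$, one has $\sum_\pi\dim\Hom(\Omega_{V,W},\sigma\otimes\pi)\leq 1$.
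\item[(iii)] For every $\pi$, one has $\sum_\sigma\dim\Hom(\Omega_{V,W},\sigma\otimes\pi)\leq 1$.
\end{enumerate}
Thus a non-zero big theta lift has a unique irreducible quotient, and taking this quotient is a bijection between the representations of the two groups which occur.
\end{thm}

The case $p\mid n$ is included. As in the classical case, we use the full orthogonal group. The proof also gives the following.

\begin{thm}\label{T:second}
\begin{enumerate}
\item[(i)] If $\dim W\geq (n+1)\dim V$, then $\Theta(\sigma)\ne0$ for every $\sigma\in\Irr(\wt{\Or}(V))$.
\item[(ii)] The representation $\Omega_{V,0}$ of $\wt{\Or}(V)$ is irreducible or zero. It is non-zero if the Witt index of $V$ is large.
\end{enumerate}
\end{thm}

Our starting point is the method of Gao--Liu--Tsai \cite{GLT25}, which builds on \cite{JLS16, GGS21}. The stabilizer of a nilpotent orbit acts on the generalized Whittaker module through a fiber product of two covers. If an $\SL_2$ in the stabilizer does not act by scalars, then the orbit can be raised. In \cite{GLT25} this is forced by Brylinski--Deligne invariants, and the Whittaker modules of theta representations are computed on Levi subgroups. We combine these two steps. For an orbit with parts equal to $n$, the computation on a Levi subgroup determines an exponent of the torus of that $\SL_2$. If the exponent is not zero, the orbit can be raised.

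After some preparation in \S\ref{S:cov} and \S\ref{S:def}, we apply this in \S\ref{S:tower}. We move far up a Witt tower and show that every constituent which can contribute to the original lift supports an orbit with many parts equal to $n+1$. We then compute the Whittaker module of $\Omega$ for that orbit, and find that a big theta lift has only one such constituent. In \S\ref{S:howe} we descend the tower again by a cancellation lemma.

Several other ideas are borrowed. The deformation in \S\ref{S:def} is due to Gomez--Gourevitch--Sahi \cite{GGS17, GGS21}, and the lattice argument there follows M{\oe}glin--Waldspurger \cite{MW87}. Lemma \ref{L:up} is an analogue of the top piece of Kudla's filtration. Proposition \ref{P:stable} is modelled on Li's stable range \cite{Li89} and on \cite{GZ14}. Lemma \ref{L:cancel} adapts an argument of Jantzen \cite{Jan07} and Lapid--M\'inguez \cite{LM16}.

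\section{Covering groups and theta representations}\label{S:cov}

All representations are smooth and genuine. We fix a non-trivial character $\psi$ of $F$, and write $\HH$ for a hyperbolic plane of either type. Unipotent subgroups are lifted canonically to covers.

\subsection{Levi subgroups}
We use the $n$-fold cover of $\Sp(\WW)$ with Brylinski--Deligne invariant $1$. The blocks of a Levi subgroup commute in this cover, and the cover of a block $\GL_j$ has quadratic form $\sum y_i^2$. Since $n$ is odd, it is the Kazhdan--Patterson cover with twisting parameter $c=b$, after a change of the embedding $\mu_n\into\mathbb{C}^\times$. The same holds for the blocks $\GL_j$ in $\wt{\Or}(V)$, where the form is $(n-1)\sum y_i^2$. For the $2n$-fold cover of $\Sp(W)$ it holds after a twist by the Weil factor of the determinant.

We write $\times$ and $\rtimes$ for normalized parabolic induction. We write $r_j$ for the normalized Jacquet functor attached to the stabilizer of an isotropic $j$-space.

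An irreducible representation $\chi$ of $\wt{\GL}_1$ is determined by its central character. If the absolute value of this character is $|\cdot|^{s/n}$, we call $s$ the \emph{exponent} of $\chi$. The unique irreducible subrepresentation $Z$ of
$$\chi\times\chi|\cdot|^{1/n}\times\cdots\times\chi|\cdot|^{(j-1)/n}$$
is a theta representation of $\wt{\GL}_j$. We call it a \emph{segment} of length $j$, which begins with $\chi$ and ends with $\chi|\cdot|^{(j-1)/n}$.

Let $\chi_0$ be the representation of $\wt{\GL}_1$ which is trivial on the canonical lift of $F^{\times n}$. If $\dim\WW=2N$, then $\Theta(\WW)=\Theta_N$ is the unique irreducible subrepresentation of
$$\chi_0|\cdot|^{-N/n}\times\cdots\times\chi_0|\cdot|^{-1/n}\rtimes 1.$$
We use the following facts, valid for all $p$.

\begin{enumerate}
\item[(T1)] The Jacquet modules of a segment are the tensor products of its consecutive subsegments. Also $r_j(\Theta_N)=Z\otimes\Theta_{N-j}$, where $Z$ is a segment whose first exponent is $-N$.
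\item[(T2)] A segment of length $j$ is generic if and only if $j\leq n$. For $j=n$ its Whittaker space is a line.
\item[(T3)] A product of segments with a common end is irreducible and independent of the order. An irreducible representation whose cuspidal support lies in $\{\chi|\cdot|^{-i/n}:i\geq0\}$ and contains $\chi$ embeds in some $Z\times\tau$, with $Z$ a segment ending with $\chi$. A product of two supercuspidal representations of different degrees is irreducible.
\end{enumerate}

For (T1), the inducing data are regular and every simple root is a point of reducibility \cite[\S I.2]{KP84}. Hence the representation lies in the one induced from the rank one subrepresentation, for each simple root. The geometric lemma then leaves only one term in its Borel Jacquet module. Statement (T2) is proved in \cite[\S I.3]{KP84} for $p\nmid n$, and the global argument of \cite[Theorem II.2.5]{KP84} extends it to $p\mid n$. Statement (T3) is part of the Zelevinsky classification for Kazhdan--Patterson covers \cite{KLZ23}.

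\subsection{Generalized Whittaker modules}
Let $\wt G$ be a finite central extension of a classical group $G$ with Lie algebra $\g$. For $X\in\g$ put $\psi_X(\exp Y)=\psi(\tr(XY))$, and let $\g^X$ be the centralizer of $X$. If $S\in\g$ is semisimple with rational eigenvalues, let $\g^S_i$ be its $i$-eigenspace.

For $X\in\g^S_{-2}$, let $\omega_X$ be the Heisenberg representation of $\exp\g^S_{\geq1}$ attached to $\psi_X$. The functor
$$\Wh_{S,X}(\pi)=(\pi\otimes\omega_X^\vee)_{\exp\g^S_{\geq1}}$$
is exact. We refer to this operation as taking \emph{Heisenberg coinvariants}. For an $\mfr{sl}_2$-triple $\gamma=(e,h,f)$ put $\Wh_f=\Wh_{h,f}$. The stabilizer $G_\gamma$ acts on $\Wh_f(\pi)$ through the fiber product of its preimages in $\wt G$ and in ${\rm Mp}(\g^h_1)$. Let $\NW(\pi)$ be the set of rational orbits of those $f$ with $\Wh_f(\pi)\ne0$.

For $\Omega_{V,W}$ one has $\g_1^h=V\otimes W$. We normalize its Weil representation as in \cite{Kud86}, so that $\Or(V)$ acts linearly. Note that $\Omega_{0,W}=\Theta(W)$.

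We recall four results, which hold for covering groups.
\begin{enumerate}
\item[(W1)] For $\pi$ of finite length, the maximal orbits in $\NW(\pi)$ are the maximal orbits in its local character expansion \cite{MW87, Var14, Pat15}.
\item[(W2)] If $f$ lies in the closure of the orbit of $X\in\g^S_{-2}$ under the centralizer of $S$, then $\Wh_{S,X}(\pi)$ is a quotient of $\Wh_f(\pi)$ \cite[Theorem A]{GGS17}.
\item[(W3)] If the orbit of $f$ is maximal in $\NW(\pi)$, then $\Wh_{S,f}(\pi)\ne0$ for every $S$ with $f\in\g^S_{-2}$. Moreover, the subgroup of $G_\gamma$ generated by unipotent elements acts on $\Wh_f(\pi)$ by roots of unity \cite[\S 1.1]{GGS21}.
\item[(W4)] Let $G$ be symplectic or orthogonal, and let $f$ have type $(n^4,1^*)$ with split multiplicity space for the part $n$. Take a long root $\SL_2$ in the corresponding factor $\Sp_4$ or $\SO_4$ of $G_\gamma$. If its unipotent elements act non-trivially on $\Wh_f(\pi)$, then $\NW(\pi)$ contains an orbit of type $(n+1,n^2,n-1,1^*)$ or $((n+1)^2,(n-1)^2,1^*)$ respectively \cite[\S\S 6--9]{JLS16}; see also \cite[\S 3]{GLT25}.
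\end{enumerate}

\section{Deformation of Whittaker pairs}\label{S:def}

\subsection{The deformation}
Fix $\gamma=(e,h,f)$, and let $z\in\g_\gamma$ be the differential of a cocharacter. For rational $t\geq0$ put $S_t=h+tz$ and $\g^t_i=\g^{S_t}_i$. Decompose
$$\g^t_1=\mfr x_t\oplus\mfr c\oplus\mfr y_t$$
into the parts of negative, zero and positive $z$-weight. The space $\mfr c$ does not depend on $t$. Put
$$\mfr w_t=\g^f\cap\g^t_1\subset\mfr y_t,$$
and call $t$ \emph{critical} if $\mfr y_t\ne0$.

Let $\varphi\in f+(\g^e\cap\g^t_{>-2})$. Take the $\psi_\varphi$-coinvariants of $\pi$ under $\exp(\g^t_{>1}+\mfr x_t)$, and then the Heisenberg coinvariants along $\mfr c$. Call the result $M_t^-(\varphi)$. Define $M_t^+(\varphi)$ with $\mfr y_t$ in place of $\mfr x_t$. If $t<t'$ and no critical value lies strictly between them, then $M_t^+(\varphi)=M_{t'}^-(\varphi)$ whenever both are defined.

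\begin{lm}\label{L:def}
One has $M_0^+(f)\simeq\Wh_f(\pi)$. Let $t>0$, and let $\varphi-f\in\g^e$ have $S_t$-degrees in the interval $(-2,-1)$.
\begin{enumerate}
\item[(i)] The group $\exp\mfr w_t$ acts on $M^-_t(\varphi)$ through the vector group $\mfr w_t$. For $x\in\g^e\cap\g^t_{-1}\simeq\mfr w_t^*$, its $\psi_x$-coinvariants are isomorphic to $M_t^+(\varphi+x)$.
\item[(ii)] These isomorphisms are equivariant, up to a character, for the stabilizer of $z,\varphi,x$ in $G_\gamma$. They commute with $\exp u$ if $u\in\g_\gamma$ has positive $z$-weight and $[u,\varphi]\in\g^t_{>-1}$.
\end{enumerate}
\end{lm}

\begin{proof}
The group $\exp\g^t_{\geq1}$ acts on the $(\exp\g^t_{>1},\psi_\varphi)$-coinvariants through a two-step nilpotent group. Its commutator form on $\g^t_1$ is $\tr(f[\cdot,\cdot])$, with radical $\mfr w_t$. The spaces $\mfr x_t$ and $\mfr y_t/\mfr w_t$ are isotropic, dual to each other, and orthogonal to $\mfr c$. The Stone--von Neumann theorem gives (i), the isomorphism being $v\mapsto\int_{\mfr x_t}\exp(y)v\,dy$. It gives the first assertion too, since $\mfr w_0=0$.

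Part (ii) follows from this formula. For its second statement, note that $[u,\g^t_{\geq1}]$ lies in $\g^t_{>1}$ and is killed by $\varphi$.
\end{proof}

Let $P=LN\subset G$ and $L_\gamma N_\gamma\subset G_\gamma$ be the parabolic subgroups defined by $z$. Let $\nu_f$ be the absolute value of the determinant of $L_\gamma$ on $\g^f\cap\mfr n$, where $\mfr n={\rm Lie}(N)$.

\begin{cor}\label{C:top}
Up to a unitary Weil factor, there is an $\wt L_\gamma$-equivariant surjection
$$\Wh_f(\pi)_{N_\gamma}\onto\Wh^L_f(r_P\pi)\otimes\nu_f^{1/2}.$$
Here the left side is unnormalized and $r_P$ is normalized.
\end{cor}

\begin{proof}
Take $x=0$ at each critical value. For large $t$ one reaches $\Wh_f^L(\pi_N)$, on which $N_\gamma$ acts trivially.

It remains to compute the modulus. An $\mfr{sl}_2$-summand of $\mfr n$ of dimension $d$ contributes $d/2$ copies of its character to $\delta_P^{1/2}$. The changes of variable in the integrals over the $\mfr x_t$ remove $(d-1)/2$ copies, the integral at $t=0$ counting for one half because of the normalization of the Weil representation. This leaves half a copy for each summand.
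\end{proof}

\subsection{Composition of Whittaker functors}\label{SS:comp}
Let $f_2\in\g_\gamma$ be nilpotent, and take $z$ to be a neutral element for $f_2$. Put $S=h+z$ and $\mfr k=\g_\gamma\cap\g^z_1$. We call an element \emph{homogeneous} if it has $S$-degree $-2$.

To form $\Wh_{f_2}(\Wh_f\pi)$, one takes coinvariants along $\g_\gamma\cap\g^z_{\geq2}$ and then Heisenberg coinvariants along $\mfr k$. The vectors of $z$-weight $i$ in $\g_\gamma$ lie in $\mfr w_{1/i}$. So we may follow the deformation up to $t=1$, prescribing the $\g_\gamma$-component of $x$ to be $f_2$ at $t=1/2$ and $0$ at all other $t<1$. (A constant comparing the trace forms is absorbed in $f_2$.) If $\varphi$ is homogeneous and $t<1$, then $[\mfr k,\varphi]\subset\g^t_{>-1}$. By Lemma \ref{L:def}(ii), the Heisenberg coinvariants along $\mfr k$ may then be taken last.

\begin{lm}\label{L:comp}
Let $X\in f+\g^e$ be homogeneous with $\g_\gamma$-component $f_2$, and put $\mfr r=\g^X\cap\g^S_1$. Assume that $\exp\mfr r$ acts trivially on the $(\exp\g^S_{>1},\psi_X)$-coinvariants of $\pi$, and that
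$$\dim\mfr w_1=\dim\mfr r+\dim\mfr k.$$
Then the Heisenberg coinvariants of $M_1^-(X)$ along $\mfr k$ are isomorphic to $\Wh_{S,X}(\pi)$.
\end{lm}

\begin{proof}
The form $\tr(X[\cdot,\cdot])$ on $\g^S_1$ has radical $\mfr r$. By comparing $h$-weights and $z$-weights, one sees that $\mfr x_1$ is isotropic, and that $\mfr c\oplus\mfr k$ is non-degenerate and orthogonal to $\mfr x_1$. If $y\in\mfr x_1$ commutes with $X$, its component of highest $z$-weight commutes with $f$, so $y=0$. Thus $\mfr x_1\cap\mfr r=0$.

Since $\dim\g^S_1=2\dim\mfr x_1+\dim\mfr c+\dim\mfr w_1$, the orthogonal of $\mfr x_1$ in $\g^S_1/\mfr r$ is $\mfr x_1+\mfr c+\mfr k$. The Stone--von Neumann theorem now applies.
\end{proof}

\subsection{The orbits of the theta representation}
In the rest of this section, $\g=\mfr{sp}(\WW)$ and $\pi=\Theta(\WW)$. We need the following weak form of the known upper bound on the orbits of $\pi$, but for all $p$ and in all ranks.

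\begin{prop}\label{P:parts}
If the orbit of $X$ lies in $\NW(\Theta_N)$, then $X^n=0$.
\end{prop}

\begin{proof}
By (W3) and (T1)--(T2), the orbits of a segment have all parts at most $n$. Now $\Theta_N$ embeds in the representation induced from a segment of the Siegel Levi subgroup. The character expansion of an induced representation is supported on induced orbits \cite[II.1.3]{MW87}; the proof is the same for covers. By (W1), every orbit in $\NW(\Theta_N)$ therefore has all parts at most $2n$.

Suppose that some $\mathcal O_0\in\NW(\Theta_{N_0})$ has a part larger than $n$. Put $N=N_0+cn$. By Corollary \ref{C:top} and (T2), one has $(n^{2c},\mathcal O_0)\in\NW(\Theta_N)$. Choose a maximal orbit above it, and let $f$ be an element of that orbit. Then $f^n\neq0$, and $f^{n-1}$ has rank at least $2c$.

If a part $m$ of $f$ occurs at least five times, its multiplicity space is isotropic. Then $f$ lies in a Levi subalgebra and is regular in a block $\mfr{gl}_m$. By (W3) and (T2), this forces $m\leq n$. The parts larger than $n$ therefore make a bounded contribution to the rank of $f^{n-1}$. So for large $c$ the type of $f$ is $(n,n,m_1,m_2,\dots)$, in some order.

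Apply Corollary \ref{C:top} with $z$ the central cocharacter of the block $\GL_n$ attached to $(n,n)$. It is the coroot of an $\SL_2$ in $G_\gamma$. By (W3) the target is non-zero, and this cocharacter acts on it by roots of unity. Computing its absolute value from (T1) and $\nu_f$, we get
$$0=-\Big(N-\frac{n-1}2\Big)+\frac12\Big(n+1+\sum_i\min(n,m_i)\Big)=\frac12\sum_i\big(\min(n,m_i)-m_i\big).$$
Hence all $m_i\leq n$, which contradicts $f^n\neq 0$.
\end{proof}

\begin{lm}\label{L:supp}
Let $S$ be rational semisimple and $\varphi\in\g^S_{\geq-2}$. If $\pi$ has non-zero $(\exp\g^S_{>1},\psi_\varphi)$-coinvariants, then $\varphi^n\in\End(\WW)$ has no component of $S$-degree less than $1-2n$.
\end{lm}

\begin{proof}
We may discard the components of $\varphi$ of degree at least $-1$. Choose $v\in\pi$ with non-zero image in the coinvariants. Choose a small graded lattice $\mathcal L=\bigoplus \mathcal L_i$ in $\g$ such that $\exp \mathcal L$ fixes $v$.

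Let $\varpi$ be a uniformizer and $m$ a large, sufficiently divisible integer. Let $a_m\in G$ act on $\g^S_i$ by $\varpi^{-mi}$, and set
$$K_m=a_m\exp(\varpi^m\mathcal L)a_m^{-1}=\exp\Big(\bigoplus_i\varpi^{m(1-i)}\mathcal L_i\Big).$$
Then $\psi_\varphi$ is a character of $K_m$, and $K_m=(K_m\cap\exp\g^S_{>1})(K_m\cap\exp \mathcal L)$. So the $(K_m,\psi_\varphi)$-average of $v$ is an average over a subgroup of $\exp\g^S_{>1}$, and it is non-zero.

Conjugate by $a_m$ and apply the local character expansion, as in \cite[I.11]{MW87} and \cite{Var14, Pat15}. Some orbit in the expansion contains an element
$$X_m=\varphi+\sum_i\varpi^{-m(1+i)}y_{m,i},$$
where the $y_{m,i}\in\g^S_i$ are bounded independently of $m$. By (W1) and Proposition \ref{P:parts}, one has $X_m^n=0$.

Expand the degree $d$ part of this equation. In a term with $s\geq1$ factors $y_{m,i}$, the degrees of these factors add up to at most $d+2(n-s)$. Its size is thus $O(|\varpi|^{-m(d+2n-s)})$. If $d<1-2n$, all these terms tend to zero, and so $(\varphi^n)_d=0$.
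\end{proof}

Assume now that $f^n=0$, and put $D(x)=\sum_{i=0}^{n-1}f^ixf^{n-1-i}$. In the situation of Lemma \ref{L:def}, apply Lemma \ref{L:supp} to $S_{t'}$ with $t'$ slightly larger than $t$. It shows that
\begin{equation}\label{E:forced}
M_t^+(\varphi+x)\neq0\quad\Longrightarrow\quad D(x)=-(\varphi^n)_{1-2n},
\end{equation}
where the subscript is the $S_t$-degree.

Through $f$, the space $\WW$ is a module over $\Lambda=F[\lambda]/(\lambda^n)$. The space $\End(\WW)^e$ is a complement to $[f,\End(\WW)]$, so it is identified with $\Ext^1_{F[\lambda]}(\WW,\WW)$. The extension given by $x$ is killed by $\lambda^n$ exactly when $D(x)=0$. Therefore
\begin{equation}\label{E:ext}
\ker\big(D|\End(\WW)^e\big)=\Ext^1_\Lambda(\WW,\WW).
\end{equation}

\begin{prop}\label{P:free}
Let $f=f'\oplus f_0$ on $\WW=\WW_1\oplus\WW_0$, where $f'$ has type $(n^{2c})$ and $f_0^n=0$. Let $\Sp_{2c}$ be the stabilizer in $\Sp(\WW_1)$ of the triple of $f'$, and let $z\in\mfr{sp}_{2c}$. Then $\exp\mfr w_t$ acts trivially on $M_t^-(f)$ for all $t>0$, and
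$$\Wh_{h+z,f}(\Theta(\WW))\simeq\Wh_f(\Theta(\WW))\simeq\Wh_{f_0}(\Theta(\WW_0)).$$
The cover of $\Sp_{2c}$ acts on $\Wh_f(\Theta(\WW))$ by a character.
\end{prop}

\begin{proof}
The module $\WW_1$ is free, hence projective and injective, over $\Lambda$. By \eqref{E:ext}, $D$ is injective on the part of $\g^e$ of non-zero $z$-weight. So \eqref{E:forced} forces $x=0$ at every step. This proves the first assertion and the first isomorphism.

Now take $z$ regular in $\mfr{sp}_{2c}$. The map of Corollary \ref{C:top} is then defined and bijective on $\Wh_f(\Theta(\WW))$ itself, and $L=\GL_n^c\times\Sp(\WW_0)$. The second isomorphism follows from (T1)--(T2). It also follows that the maximal unipotent subgroups of $\Sp_{2c}$ act trivially, and these generate $\Sp_{2c}$.
\end{proof}

\section{Witt towers and raisable orbits}\label{S:tower}

To treat both towers at once, let $U$ be one of $V,W$ and let $U'$ be the other. Write $G(U)$ for the isometry group of $U$, and $\Omega_{U,U'}$ for the representation attached to the pair, in either order. Put
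$$(a_U,\epsilon)=\begin{cases}(\tfrac12\dim U,\ 1)&\text{if $U$ is symplectic},\\ (\tfrac12\dim U-1,\ 2)&\text{if $U$ is quadratic}.\end{cases}$$

\begin{dfn}
A segment in a Levi subgroup of $G(U)$ has \emph{defect} $d$ if its first exponent is $-a_U+d/2$. A representation $\rho$ of a cover of $G(U)$ has a \emph{tail} of length $j$ and defect $d$ if there is a non-zero map $\rho\to Z\rtimes\rho'$, where $Z$ is such a segment of length $j$.
\end{dfn}

\subsection{Going up a tower}
For the orbit defining $\Omega$, one has
\begin{equation}\label{E:slice}
\g^e=\g_\gamma\oplus\mfr t\oplus\mfr a.
\end{equation}
Here $\mfr t\simeq V\otimes W$ has $h$-weight $n-2$, and $\mfr a$ lies in $\bigoplus_{i=1}^{n-2}\End(V)\otimes e^i$. The map $D$ kills $\g_\gamma\oplus\mfr t$. Each of the four $\Ext^1_\Lambda$ groups between $\Lambda/\lambda$ and $\Lambda/\lambda^{n-1}$ is a line. So by \eqref{E:ext}, $D$ is injective on $\mfr a$.

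\begin{lm}\label{L:up}
\begin{enumerate}
\item[(i)] Let $U^+=U\oplus\HH^j$. There is a surjection
$$r_j(\Omega_{U^+,U'})\onto Z\otimes\Omega_{U,U'},$$
where $Z$ is a segment of length $j$ and defect $\dim U'$. If $U=W$, then $Z$ depends on $V$ only through its dimension and discriminant.
\item[(ii)] The representation $\Omega_{V,0}$ is semisimple.
\end{enumerate}
\end{lm}

\begin{proof}
We use Corollary \ref{C:top} and (T1). Let $2N$ be the dimension of the ambient space for the pair $(U^+,U')$.

Suppose that $U=W$. Then $N=a_{U^+}+kb$, and $\nu_f$ exceeds the modulus character of the parabolic subgroup of $\Sp(U^+)$ by $|\det|^k$. The first exponent is $-N+kn/2=-a_{U^+}+k/2$. The Weil factor depends only on the dimension and discriminant of $V$ \cite{Kud86}. This proves (i) in this case.

Suppose that $U=V$, and put $k^+=\dim U^+$, so that $N=k^+b+l$. We get a surjection onto $\Xi_j\otimes\Omega_{V,W}$. Here $\Xi_j$ is a twist, by a real power of $|\det|$, of the Whittaker module of type $((n-1)^j)$ of a segment of length $j(n-1)$.

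For $j=1$ it is non-zero by (T2). It is a multiple of a twist $\chi$ of $\chi_0$, whose exponent is
$$-(n-1)\Big(N-\frac{n-2}2\Big)+n\big(b(k^+-1)+l\big)-n\,a_{U^+}=-a_{U^+}+l.$$
The three terms come from the segment, from $\nu_f^{1/2}$, and from the normalization of $r_1$.

If $W=0$, then $\mfr t=0$. Once the $\g_\gamma$-components are prescribed to be zero, \eqref{E:forced} forces $x=0$ at every step. So the surjection is then an isomorphism. By transitivity of Jacquet functors, the Jacquet modules of $\Xi_j$ are tensor products of twists of the $\Xi_i$. In particular, its Borel Jacquet module is a non-zero multiple of $\chi\otimes\chi|\cdot|^{1/n}\otimes\cdots\otimes\chi|\cdot|^{(j-1)/n}$.

No $\Xi_j$ with $j\geq2$ has a supercuspidal subquotient. Otherwise, by (T3), $\Xi_{j+1}$ would have an irreducible subquotient $\chi'\times\tau\simeq\tau\times\chi'$ with $\tau$ supercuspidal of degree $j$. Then $\chi'$ would be both the first and the last member of the segment, which is absurd.

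Hence $\Xi_j$ embeds in the representation induced from its Borel Jacquet module, and all its constituents are the segment $Z$ beginning with $\chi$. Since $Z$ occurs once in the principal series, $\Xi_j$ is a non-zero direct sum of copies of $Z$. This proves (i).

We prove (ii) by induction on the Witt index. If $V$ is anisotropic, the group is compact. If $V=\HH$, a subgroup of finite index acts by a character. Otherwise write $V=V_1\oplus\HH$ with $V_1\neq0$. Then $\Omega_{V,0}$ is the direct sum of its supercuspidal part, which is semisimple, and a complement $M$. By the above, every non-zero subquotient of $M$ has $r_1\ne0$. Also $r_1(M)$ is a direct sum of representations $\chi\otimes\sigma$, with $\sigma$ an irreducible summand of $\Omega_{V_1,0}$. So $M$ embeds in a direct sum of the $\chi\rtimes\sigma$.

The exponent $-a_V$ of $\chi$ is negative and does not occur in $r_1(\sigma)$. By the geometric lemma, $\chi\otimes\sigma$ is the only constituent of $r_1(\chi\rtimes\sigma)$ which begins with $\chi$, and it occurs once. The image of $M$ in each $\chi\rtimes\sigma$ is therefore irreducible or zero, and $M$ is semisimple.
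\end{proof}

\subsection{Raising along a tail}
Let $E$ be a quadratic space if $U$ is symplectic, and a symplectic space if $U$ is quadratic. Suppose that
$$U=(E\otimes J_{n+1})\oplus U_0.$$
Write $\FF_E$ for the generalized Whittaker functor of the corresponding orbit of $G(U)$, which has type $((n+1)^{\dim E},1^*)$. Its values are representations of a cover of $G(E)\times G(U_0)$. One has
\begin{equation}\label{E:FF}
\FF_{E'}\circ\FF_E\simeq\FF_{E\oplus E'}.
\end{equation}
Indeed, in \S\ref{SS:comp} the vectors of $\g^f$ joining $E\otimes J_{n+1}$ to $U_0$ have $h$-weight $-n$ and $z$-weight at most $n$. Hence $\mfr w_t\subset\g_\gamma$ for $t\leq1$. Lemma \ref{L:comp} applies with $X=f+f_2$ and $\mfr r=0$.

\begin{prop}\label{P:raise}
Let $d\geq0$ be a multiple of $\epsilon$. If $\rho$ has a tail of defect $d$ and length $j\geq2nd$, then $\FF_E(\rho)\ne0$ for some $E$ of dimension $d$.
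\end{prop}

\begin{proof}
We may assume that $d>0$. Split the segment into $Z_1$, of length $j-2n$, and its last $2n$ members. Then $r_{j-2n}(\rho)$ has a quotient $Z_1\otimes\rho_1$. Here $\rho_1$ is a representation of a cover of some $G(U_1)$, with a tail of length $2n$ and the same defect $d$.

We claim that $\FF_E(\rho_1)\neq0$ for some $E$ of dimension $\epsilon$. Suppose not. By (W2), neither of the raised orbits in (W4) lies in $\NW(\rho_1)$, since the blocks other than those of size $n+1$ can be scaled to zero. Let $f$ be the orbit $(n^4,1^*)$ in (W4), regular in the blocks $\GL_n\times\GL_n$ of a Levi subgroup. Then the long root subgroups $\SL_2$ act on $\Wh_f(\rho_1)$ by roots of unity. The square of the central cocharacter of the first block $\GL_n$ is a product of their coroots, so it also acts by roots of unity.

On the other hand, Corollary \ref{C:top}, (T2) and the tail of $\rho_1$ give a non-zero quotient of $\Wh_f(\rho_1)$. For both types of $U$, the character $\nu_f^{1/2}$ restricts on this cocharacter to $|\cdot|^{a_{U_1}-(n-1)/2}$. The first $n$ members of the tail contribute the power $-a_{U_1}+d/2+(n-1)/2$ of $|\cdot|$. So the cocharacter acts on the quotient with absolute value $|\cdot|^{d/2}$. This contradicts $d>0$, and proves the claim.

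Now apply Corollary \ref{C:top} to $\FF_E(\rho)$. Up to a Weil factor, $r_{j-2n}(\FF_E\rho)$ has the non-zero quotient
$$Z_1|\det|^{\epsilon/2}\otimes\FF_E(\rho_1).$$
The first exponent has increased by $\epsilon n/2$, while $a_U$ has decreased by $\epsilon(n+1)/2$. Thus $\FF_E(\rho)$ has a tail of length $j-2n$ and defect $d-\epsilon$. We conclude by induction and \eqref{E:FF}.
\end{proof}

\subsection{The Whittaker module of $\Omega$ in the stable range}

\begin{prop}\label{P:stable}
Let $U=(E\otimes J_{n+1})\oplus U_0$ with $\dim E=\dim U'$. There is a constant $c\in F^\times$, independent of $E$ and $U'$, such that $\FF_E(\Omega_{U,U'})=0$ unless $E\simeq cU'$. If $E\simeq cU'$, then $\FF_E(\Omega_{U,U'})$ is either zero or isomorphic to
$${\rm ind}_{\wt\Delta}^{\wt G(U')\times\wt G(E)}(\eta)\otimes\Omega_{U_0,0},$$
up to a character of $\wt G(U_0)$. Here $\Delta$ is the graph of an isometry $cU'\to E$, $\eta$ is a genuine character, and ${\rm ind}$ is compact induction. If $U=W$, the second alternative holds.
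\end{prop}

\begin{proof}
We follow \S\ref{SS:comp}, with $f$ the element defining $\Omega$ and $f_2$ the element defining $\FF_E$. The $z$-weights on $U$ are $0$ and the odd integers in $[-n,n]$.

\emph{Step 1: the deformation.} Let $t<1$ be critical, and assume inductively that $\varphi$ is homogeneous. Decompose $x$ by \eqref{E:slice}. Its component in $\g_\gamma$ is prescribed. By \eqref{E:forced} there is at most one possible value for its component in $\mfr a$. That value is homogeneous, because $\varphi^n$ has $S$-degree $-2n$ and $D$ lowers the degree by $2n-2$.

A vector of $\mfr t$ of $z$-weight $-i$ has $S_t$-degree $n-2-ti$. For $t<1$ this can equal $-1$ only if $i=n$ and $t=(n-1)/n$, and such a vector is homogeneous. These vectors form a space isomorphic to $\Hom(U',E)$.

So the only free parameter is one element $T\in\Hom(U',E)$. By Lemma \ref{L:def}, $\FF_E(\Omega_{U,U'})$ is the space of compactly supported sections of an equivariant sheaf on $\Hom(U',E)$. Its stalk at $T$ is either zero, or the Heisenberg coinvariants of $M_1^-(X)$ along $\mfr k$ for a unique homogeneous $X=X_T$. If the stalk is non-zero, Lemma \ref{L:supp} for $t$ close to $1$ gives $X^n=0$.

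\emph{Step 2: the equation $X^n=0$.} Write $\WW=\WW_1\oplus\WW_0$, where $\WW_0$ is the ambient space of the pair $(U_0,0)$. The homogeneous vectors of $\g_\gamma\oplus\mfr a$ have even non-zero $z$-weight, so they do not involve $U_0$. Neither does $T$. Hence $X=X_1\oplus f_0$, with $f_0$ the element defining $\Omega_{U_0,0}$. We show that $T$ is a similitude with a fixed multiplier, and that all Jordan blocks of $X_1$ have size $n$. Below, $T$ and $T^*$ denote the two mutually adjoint blocks of the corresponding element of $\mfr t$.

Suppose that $U=W$. Then $\mfr a$ has $z$-weight zero and $X=f+f_2+T$. The $S$-degrees on $\WW_1$ lie in $[-n,n]$, and the spaces of degree $\pm n$ are copies of $E$. The only possible component of $X_1^n$ is the map between them, which is $f_2^n+T^*f^{n-2}T$. It vanishes exactly when $T$ is a similitude with a certain fixed multiplier.

The map $X_1^{n-1}$ is injective in degree $n$, and it maps degree $n-2$ onto degree $-n$. So its rank is at least $2k$. Since $\dim\WW_1=2kn$, the type of $X_1$ is $(n^{2k})$.

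Suppose that $U=V$. Put $V_1=E\otimes J_{n+1}$, so that $\WW_1=(V_1\otimes J_{n-1})\oplus W$. By the \emph{corner} of an endomorphism we mean its block from $V_1\otimes(\text{highest weight})$ to $V_1\otimes(\text{lowest weight})$. We view it in $\End(V_1)$, normalized so that $f^{n-2}$ has corner $1$.

Write $X_1=Y+T$, where $Y$ is the block on $V_1\otimes J_{n-1}$. The matrix $Y$ is of block Hessenberg form. So the corner of $(\lambda-Y)^{-1}$ is $q(\lambda)^{-1}$ for a monic matrix polynomial $q$ of degree $n-1$. Eliminating $W$, we find that the corner of $(\lambda-X_1)^{-1}$ is
$$\big(q(\lambda)-\lambda^{-1}TT^*\big)^{-1}.$$
The corner of $X_1^i$ is $0$ for $i<n-2$, it is $1$ for $i=n-2$, and it is $A:=(n-1)f_2$ for $i=n-1$. As $X_1^n=0$, the displayed corner equals $\lambda^{1-n}(1+A\lambda^{-1})$. Inverting and comparing the coefficients of $\lambda^{-1}$ gives $TT^*=A^n$. So $T$ is again a similitude with a fixed multiplier.

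The rank of $X_1^{n-1}$ is at least that of $A$, which is $n\dim W$. Since $\dim\WW_1=n^2\dim W$, all blocks of $X_1$ have size $n$.

\emph{Step 3: the stalk.} Let $T$ be a similitude with $X_T^n=0$, and let $\Delta$ be its stabilizer in $G(U')\times G(E)$. Choose a neutral element $h_X$ for $X$ which commutes with $S$ and $\Delta$, and agrees with $S$ on $\WW_0$. Then $S-h_X$ and $\Delta$ belong to the Lie algebra and the group $\Sp_{2c}$ of Proposition \ref{P:free}, applied to $X$. That proposition gives the first hypothesis of Lemma \ref{L:comp}.

We check the second hypothesis. By parity of $S$-degrees, $\mfr r$ is the space of $\Lambda$-maps $\WW_1\to\WW_0$ of degree $1$.
\begin{enumerate}
\item[--] Let $U=W$. Then $\WW_1$ is free on generators of degrees $n$ and $n-2$, and $\WW_0$ lies in degree $0$. So $\mfr r=0$. Also $\mfr w_1=\mfr k$.
\item[--] Let $U=V$, and put $m=\dim W\cdot\dim U_0$. Then $\dim\mfr k=m$. The space $\mfr w_1$ consists of the vectors $y\otimes f^i$, where $0\leq i\leq b$ and $y$ joins $U_0$ to $V_1$ with $z$-weight $2i+1$. So $\dim\mfr w_1=(b+1)m$.

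As a graded space, $\WW_1\simeq W\otimes J_n\otimes J_n$. It is thus free on $\dim W$ generators in each of the degrees $0,2,\dots,2n-2$. The positive degrees of $\WW_0$ are $1,3,\dots,n-2$, each with multiplicity $\dim U_0$. So $\dim\mfr r=bm$.
\end{enumerate}

By Lemma \ref{L:comp} and Proposition \ref{P:free}, the stalk is $\Wh_{S,X}(\Theta(\WW))\simeq\Omega_{U_0,0}$, and $\wt\Delta$ acts on it by a character. The similitudes with the given multiplier form a single closed orbit, if they exist. The sections of the sheaf are therefore compactly induced from the stalk \cite[2.23]{BZ76}. If $U=W$, no component in $\mfr a$ arises in Step 1, so every such similitude does give this stalk.
\end{proof}

For $\tau\in\Irr(\wt G(U'))$, let $\Theta_U(\tau)$ be its big theta lift to $U$. The functor $\FF_E$ commutes with coinvariants under $\wt G(U')$. Hence $\FF_E(\Theta_U(\tau))$ is zero unless $E\simeq cU'$, and
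\begin{equation}\label{E:lift}
\FF_{cU'}(\Theta_U(\tau))\simeq\tau^\natural\otimes\Omega_{U_0,0}\quad\text{or}\quad 0.
\end{equation}
Here $\tau^\natural$ is $\tau^\vee$, transported along $\Delta$ and twisted by $\eta$. It is irreducible and determines $\tau$. For $U=W$ the first alternative holds and $\Omega_{U_0,0}=\Theta(U_0)\ne0$. This proves Theorem \ref{T:second}(i).

\section{Howe duality}\label{S:howe}

\subsection{Reduction to induced representations}
Let $U^+=U\oplus\HH^j$ with $j$ large, and write $U^+=(cU'\otimes J_{n+1})\oplus U_0$. Put $\FF=\FF_{cU'}$, and let $Z$ be the segment in Lemma \ref{L:up}. By Propositions \ref{P:raise} and \ref{P:stable}, we have:
\begin{equation}\label{E:star}
\begin{gathered}
\text{if $\rho$ is a subquotient of $\Omega_{U^+,U'}$ with a non-zero map}\\
\text{to some $Z\rtimes\rho'$, then $\FF(\rho)\ne0$.}
\end{gathered}
\end{equation}

\begin{prop}\label{P:red}
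Assume that $\Omega_{U_0,0}$ is irreducible. Let $\tau\in\Irr(\wt G(U'))$ with $Y=\Theta_U(\tau)\neq0$. There is an irreducible subquotient $\rho_\tau$ of $\Theta_{U^+}(\tau)$ with
$$\FF(\rho_\tau)\simeq\tau^\natural\otimes\Omega_{U_0,0},\qquad r_j(\rho_\tau)\onto Z\otimes Y.$$
In particular $Y$ has finite length, the $\rho_\tau$ are pairwise non-isomorphic, and for each $\xi\in\Irr(\wt G(U))$ there is an injection
\begin{equation}\label{E:inj}
\Hom(\Omega_{U,U'},\xi\otimes\tau)\into\Hom(\rho_\tau,Z\rtimes\xi).
\end{equation}
\end{prop}

\begin{proof}
Lemma \ref{L:up} gives a surjection $r_j(\Theta_{U^+}(\tau))\onto Z\otimes Y$. Let $I\ne0$ be the image of the adjoint map $\Theta_{U^+}(\tau)\to Z\rtimes Y$. By \eqref{E:star}, $\FF$ is non-zero on every non-zero subrepresentation of $I$. By \eqref{E:lift}, $\FF(I)$ is the irreducible representation $\tau^\natural\otimes\Omega_{U_0,0}$.

Take a non-zero finitely generated $I_1\subset I$. The image of $r_j(I_1)$ in $Z\otimes Y$ is non-zero and finitely generated, so it has an irreducible quotient $Z\otimes\xi$. Thus $I_1$ has a non-zero map to $Z\rtimes\xi$, which has finite length. An irreducible subrepresentation of the image is a subquotient $I'/I''$ of $I$, and $\FF(I'/I'')\neq0$ by \eqref{E:star}.

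Since $\FF$ is exact and $\FF(I)$ is irreducible, we get $\FF(I'')=0$, and hence $I''=0$. So $\rho_\tau:=I'$ is an irreducible subrepresentation of $I$ with $\FF(I/\rho_\tau)=0$.

Let $Z\otimes Y_1$ be the image of $r_j(\rho_\tau)$ in $Z\otimes Y$. The map $I\to Z\rtimes(Y/Y_1)$ factors through $I/\rho_\tau$, so it vanishes by \eqref{E:star}. Its adjoint is surjective, and therefore $Y_1=Y$. The remaining statements follow from the finite length of $r_j(\rho_\tau)$ and from Frobenius reciprocity.
\end{proof}

The hypothesis always holds for $U=W$. We now use this case to verify it for $U=V$.

\subsection{The representation $\Omega_{V,0}$}

\begin{prop}\label{P:irr}
If the Witt index of $V$ is large, then $\Omega_{V,0}$ is irreducible.
\end{prop}

\begin{proof}
We first show that it is non-zero. By Kostant's theorem on the regular slice of $\mfr{gl}(J_{n-1})$, there are constants $c_i$ such that
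$$X(a)=f+\sum_{i=1}^{n-1}c_ia^ie^{i-1}$$
has characteristic polynomial $(\lambda^n-a^n)/(\lambda-a)$. Then $X(a)^n=a^n$ and $c_1\neq0$.

Let $V=E\otimes J_n$ for a quadratic space $E$, and let $A\in\mfr o(V)$ be nilpotent of type $(n^{\dim E})$. Substituting $A$ for $a$ gives a homogeneous element $X=X(A)$ of $\mfr{sp}(V\otimes J_{n-1})$ with $X^n=0$. The corner of $X^{n-1}$ is a non-zero multiple of $A$, of rank $(n-1)\dim E$. So all blocks of $X$ have size $n$.

By Proposition \ref{P:free}, one has $\Wh_{S,X}(\Theta(\WW))\ne0$. The element $f$ is a limit of conjugates of $X$ under the cocharacter of $z$. By (W2), $\Omega_{V,0}\neq0$. Every Witt tower contains a space $E\otimes J_n$. By Lemma \ref{L:up}(i), $\Omega_{V,0}\ne0$ for all large $V$.

Let $V_1,V_2$ be the two quadratic spaces with a given large dimension and a given discriminant. Apply Proposition \ref{P:red} with $U=W=0$ and $U'=V_i$. The segment $Z$ is the same for $i=1,2$. The representations $\rho_\sigma$ for $V_1$ differ from those for $V_2$, by the vanishing statement of Proposition \ref{P:stable}. So by \eqref{E:inj},
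$$\sum_{i=1}^2\sum_\sigma\dim\Hom(\Omega_{V_i,0},\sigma)$$
is at most the length of the socle of $Z\rtimes1$. That length is at most the multiplicity of $Z$ in $r_j(Z\rtimes1)$.

Let $(x,x+1,\dots,y)$ be the exponents of $Z$. By the geometric lemma, the exponents in the Borel Jacquet module of $Z\rtimes1$ are the shuffles of $(x,\dots,i)$ with $(-y,\dots,-i-1)$, for $x-1\leq i\leq y$. Such a shuffle can equal $(x,\dots,y)$ only for $i=y$ or $i+1=-y$, and then in only one way. The multiplicity is thus at most $2$.

Both $\Omega_{V_i,0}$ are non-zero, and they are semisimple by Lemma \ref{L:up}(ii). Hence both are irreducible.
\end{proof}

\subsection{A cancellation lemma}

\begin{lm}\label{L:cancel}
Let $Z$ be a segment whose last exponent is negative. For $\xi\in\Irr(\wt G(U))$, the socle of $Z\rtimes\xi$ is irreducible, and it determines $\xi$.
\end{lm}

\begin{proof}
Let $\chi$ be the end of $Z$, and put $\mathcal C=\{\chi|\cdot|^{-i/n}:i\geq0\}$. Let $\mathcal S$ be the set of products of segments ending with $\chi$, including the empty product. By (T3), its members are irreducible and are determined by their cuspidal supports.

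Call an irreducible $\xi_0$ \emph{reduced} if none of its Jacquet modules has a subquotient $\kappa\otimes\xi'$ in which the cuspidal support of $\kappa$ lies in $\mathcal C$ and contains $\chi$. If $\xi$ is not reduced, some Jacquet module has an irreducible quotient of this form. By (T3), $\xi$ then embeds in $Z'\rtimes\xi''$, with $Z'$ a segment ending with $\chi$ and $\xi''$ irreducible. Repeating this, we get
$$\xi\into\Sigma\rtimes\xi_0,\qquad\Sigma\in\mathcal S,\quad\xi_0\text{ reduced}.$$

Let $(\Sigma,\xi_0)$ be any such pair. Suppose that $\Sigma'\otimes\xi'$, with $\Sigma'\in\mathcal S$, is a subquotient of a Jacquet module of $\Sigma\rtimes\xi_0$. By the geometric lemma, $\Sigma'$ is a subquotient of a product $\Sigma_1\times\kappa\times\Sigma_2$. Here $\Sigma_1$ is a left factor of a Jacquet module of $\Sigma$, $\kappa$ comes from a Jacquet module of $\xi_0$, and $\Sigma_2$ comes from $\Sigma$ with its exponents negated.

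All exponents in $\mathcal C$ are negative, so $\Sigma_2$ is absent. Since $\xi_0$ is reduced, $\chi$ does not occur in $\kappa$. So $\chi$ occurs in $\Sigma'$ at most as often as in $\Sigma$. If it occurs equally often, then $\Sigma_1=\Sigma$, because $\chi$ is the last member of each segment. In that case the degree of $\Sigma'$ is at least that of $\Sigma$. If the degrees are also equal, then $\kappa$ is absent and the term is $\Sigma\otimes\xi_0$.

It follows that $\Sigma\otimes\xi_0$ occurs exactly once, so the socle of $\Sigma\rtimes\xi_0$ is irreducible. If two pairs give the same socle, the inequalities above hold in both directions, and the pairs coincide.

Finally, $Z\rtimes\xi$ embeds in $(Z\times\Sigma)\rtimes\xi_0$, and $Z\times\Sigma\in\mathcal S$. So its socle is irreducible and determines $Z\times\Sigma$ and $\xi_0$. It thus determines $\Sigma$, and hence the socle $\xi$ of $\Sigma\rtimes\xi_0$.
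\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Proposition \ref{P:irr}, Proposition \ref{P:red} applies to both $U=V$ and $U=W$ when $j$ is large. This gives (i).

For (ii) and (iii), choose $U=W$ if $k\leq2l+1$, and $U=V$ otherwise. The last exponent of $Z$ is $-a_U-1+\frac12\dim U'$. It equals $k/2-l-1$ in the first case and $l-k/2$ in the second. Both are negative, so Lemma \ref{L:cancel} applies.

Fix $\tau\in\Irr(\wt G(U'))$ with non-zero lift. The irreducible representation $\rho_\tau$ embeds in $Z\rtimes\xi$ for at most one $\xi$, and then in a unique way up to a scalar. By \eqref{E:inj},
$$\sum_\xi\dim\Hom(\Omega_{U,U'},\xi\otimes\tau)\leq1.$$
Now fix $\xi\in\Irr(\wt G(U))$. The socle of $Z\rtimes\xi$ is irreducible, and the $\rho_\tau$ are pairwise non-isomorphic. So \eqref{E:inj} also gives
$$\sum_\tau\dim\Hom(\Omega_{U,U'},\xi\otimes\tau)\leq1.$$
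These two inequalities are (ii) and (iii), in some order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:second}]
Part (i) was proved after \eqref{E:lift}. For (ii), the representation $\Omega_{V,0}$ is semisimple by Lemma \ref{L:up}(ii). By Theorem \ref{T:main}(iii) with $W=0$, it has at most one irreducible summand. It is non-zero for large Witt index by Proposition \ref{P:irr}.
\end{proof}

\end{document}
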